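\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{clm}{Claim}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}

\title{On polynomial bounds for approximate rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

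\begin{document}

\begin{abstract}
A $K$-approximate subring is a symmetric subset $X$ of a ring whose pairwise sums and products lie in $K$ additive translates of $X$.

We show that a finite $K$-approximate subring of any associative ring is covered by $K^{O(1)}$ cosets of a subring in which, modulo a nilpotent ideal, its sumset has density $K^{-O(1)}$. The exponents are absolute. The same method gives a sum-product theorem with a power saving that holds uniformly in all rings. In torsion-free rings the subring is nilpotent of class $O(\log K)$, which solves a problem of Krupi\'nski and Machado for these rings.

The proofs use entropy in place of locally compact models. The main tool is a compression theorem for random homomorphisms of low rank and small doubling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Erd\H{o}s and Szemer\'edi \cite{ES} proved that a finite set of integers grows by a fixed power under addition or under multiplication. Applications of sum-product theorems, such as those to growth and expansion in groups \cite{He,BG}, depend on having a power. Power savings are known in fields \cite{BKT}, for sets with few zero divisors \cite{Ta}, and, under non-concentration hypotheses, in $\ZZ/q\ZZ$ and in quotients of rings of integers \cite{Bo,SG,TZ}.

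Krupi\'nski and Machado \cite{KM} found a statement valid in every ring: a set that fails to grow is controlled by a subring which is nilpotent modulo a finite ideal. Their proof uses compactness, and gives an unspecified unbounded function in place of the power. We prove that the growth is by a power. Rings are associative, and need not be commutative or unital.

\begin{theorem}[Power saving in all rings]\label{thm:sp}
For every $\varepsilon>0$ there is $\delta>0$ such that, for every ring $R$ and every finite nonempty $A\subseteq R$,
\begin{itemize}
\item either $\max(|A+A|,|A+A\cdot A|)>|A|^{1+\delta}$,
\item or there are a subring $R'\subseteq R$ and a finite ideal $I\lhd R'$ such that $R'/I$ is nilpotent, $A$ is covered by $|A|^{\varepsilon}$ cosets of $R'$, and $|A+I|\le|A|^{1+\varepsilon}$.
\end{itemize}
\end{theorem}

The underlying results concern approximate rings. A set $X=-X$ containing $0$ is a \emph{$K$-approximate subring} if $K$ additive translates of $X$ cover $(X+X)\cup X\cdot X$. We always take $K\ge2$, and write $nX$ for the $n$-fold sumset. By \cite[Theorem 1.3]{KM}, a finite such $X$ is $N_2$-commensurable with an $N_1$-approximate subring $Y$, and the ring generated by $Y$ is nilpotent of class $N_4$ modulo an ideal reached from $Y$ in $N_3$ rounds of ring operations. Here the $N_i$ depend only on $K$. Problem 1.5 of \cite{KM} asks whether $N_1,N_2,N_3$ can be polynomial and $N_4$ logarithmic. The covering number $N_2$ is singled out there as the main difficulty. We bound it polynomially in all rings, in two forms.

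\begin{theorem}[Polynomial structure theorem]\label{thm:main}
Let $X$ be a finite $K$-approximate subring of a ring $R$. There are a subring $S\subseteq R$, finitely generated as an additive group, and a nilpotent ideal $J\lhd S$ such that:
\begin{enumerate}
\item $X$ is covered by $K^{O(1)}$ cosets of $S$;
\item $S/J$ is finite and semi-simple;
\item the image of $2X\cap S$ in $S/J$ has at least $K^{-O(1)}|S/J|$ elements.
\end{enumerate}
\end{theorem}

\begin{theorem}[Finite-by-nilpotent form]\label{thm:fbn}
Let $X$ be a finite $K$-approximate subring of $R$, and let $0<\gamma\le1$. There are a subring $R'$ and a finite ideal $I\lhd R'$ such that $R'/I$ is nilpotent, $X$ is covered by $K^{O(1/\gamma^2)}$ cosets of $R'$, and $|X+I|\le K^{O(1)}|X|^{1+\gamma}$.
\end{theorem}

All implied constants are absolute. This separates rings from groups. The covering number in the Breuillard--Green--Tao theorem \cite{BGT} is quasi-polynomial, but cannot be made polynomial \cite{Gu}; see also Eberhard's example in \cite{BT}.

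Without torsion we obtain the complete answer to the problem.

\begin{theorem}\label{thm:tf}
A finite $K$-approximate subring of a torsion-free ring is covered by $K^{O(1)}$ cosets of a nilpotent subring whose additive rank and nilpotency class are $O(\log K)$.
\end{theorem}

This applies, for instance, to $M_n(\mathbb{C})$, with no dependence on $n$. For rings with torsion we do not settle the parts of the problem concerning $N_3$ and $N_4$. Theorems \ref{thm:sp} and \ref{thm:fbn} control $I$ through the size of a sumset, whereas \cite{KM} places $I$ inside a bounded iterate of $X$, and we do not bound the class.

\begin{problem}
In Theorem \ref{thm:fbn}, can one have $K^{O(1)}$ cosets, $|X+I|\le K^{O(1)}|X|$, and class $O(\log K)$?
\end{problem}

\subsection{Overview of the methods}
No inverse theorem for sumsets is used, except for the rank bound in Theorem \ref{thm:tf}. The proof has three parts.

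Section \ref{sec:comp} is linear algebra. Flanders \cite{Fl} showed that a linear space of matrices of low rank has a large common block of zeros. We prove a version for random homomorphisms of finite abelian groups, assuming only that in every quotient the doubling is small compared with the entropy.

In Section \ref{sec:ring} we choose an additive subgroup $\Gamma$ minimizing an entropy functional with a penalty term, in the spirit of Gowers, Green, Manners and Tao \cite{GGMT}. The compression theorem turns the inequalities expressing minimality into exact algebra: $S=\Gamma+\Gamma\Gamma$ is a ring, and almost invariant subgroups of finite $S$-bimodules are close to sub-bimodules.

In Sections \ref{sec:growth} and \ref{sec:structure} we deform $X$ into a subgroup by repeatedly passing, at random, to a sum or to a fibre of a sum. These are the moves of \cite{GGMT}, run as in Ar{\i}kan's polarization process \cite{Ar}. Entropy does not increase on average, and a growth estimate shows that little of the semi-simple quotient of $S$ is lost. The outcome is a small ideal containing almost all of the non-nilpotent part of $S$.

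\section{Preliminaries}

The letter $C$ denotes absolute constants which may change from line to line. For a finite group $G$ put $\ell(G)=\log|G|$. A product of additive subgroups, such as $\Gamma N$ or $S^j$, means the additive span of the products.

\subsection{Entropy}
We write $\HH$ for entropy and $\II$ for mutual information. An \emph{ensemble} in an abelian group $G$ is a pair $Y=(y\mid\omega)$ of random variables with finitely many values, where $y\in G$. Its \emph{fibres} $Y_\omega$ are the conditional laws of $y$, and its entropy is $h(Y)=\HH(y\mid\omega)$. A random variable is an ensemble with one fibre. A sum of ensembles is always formed from independent copies, and is conditioned on all their conditions.

A \emph{refinement} of $Y$ is an ensemble $Y|u=(y\mid\omega,u)$. Its \emph{cost} is $h(Y)-h(Y|u)$. For a subgroup $W$, we write $Y/W$ for the image of $Y$ in $G/W$, and $Y|W$ for the refinement by the coset $y+W$. The \emph{difference} of $Y$ is $y-y'$, where $y'$ is a conditionally independent copy of $y$ given $\omega$. The \emph{span} of $Y$ is the group generated by the values of the difference. Translating fibres changes none of the entropies below, so we may regard $Y$ as taking values in its span. Put
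\[
\Delta(Y,Z)=h(Y+Z)-h(Y),\qquad \delta(Y)=\Delta(Y,Y).
\]

\begin{fact}\label{fact:ent}
\begin{enumerate}
\item $\Delta(Y,Z)\ge0$ is the average of $\Delta$ over pairs of fibres. It does not increase when $Z$ is refined or loses a summand. Also $\Delta(Y,Z)\le\Delta(Y,P)+\Delta(P,Z)$.
\item \emph{(Fibring.)} $\Delta(Y,Z)\ge\Delta(Y/W,Z/W)+\Delta(Y|W,Z|W)$. In particular, $\delta(Y+Z)\le\delta(Y)+\delta(Z)$.
\item Let $Y^+=Y+Y$ and $Y^-=(y_1\mid\omega_1,\omega_2,y_1+y_2)$. Then $h(Y^\pm)=h(Y)\pm\delta(Y)$, and for every endomorphism $x$,
\[
\Delta(Y^+,xY^+)+\Delta(Y^-,xY^-)\le2\Delta(Y,xY).
\]
\item Let $Y^*$ be a refinement of $Y$ of cost $i$. Then $\delta(Y^*)\le\Delta(Y^*,Y)\le\delta(Y)+i$. For any homomorphisms $\phi_u$ indexed by the fibres of $Y^*$,
\[
\EE_u h(\phi_uY)\le\EE_u h(\phi_uY^*_u)+\delta(Y)+i.
\]
\item A random variable with $\delta=0$ is uniform on a coset of a finite subgroup.
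\end{enumerate}
\end{fact}

These are standard; see \cite{GMT,GGMT}. Part (3) is fibring for the sum map $G\times G\to G$. The last inequality in (4) is the average of $h(\phi_uY)\le h(\phi_uY_u^*)+\Delta(Y_u^*,Y)$.

\subsection{Approximate subrings}
Let $X$ be a finite $K$-approximate subring of $R$, and put $L=\log K$. Let $\xi$ be uniform on $X$. For an additive subgroup $\Gamma$ put $c(\Gamma)=\HH(\xi+\Gamma)$ and $X_\Gamma=(\xi\mid\xi+\Gamma)$.

\begin{fact}\label{fact:app}
\begin{enumerate}
\item $|nX|\le K^{n-1}|X|$ and $|X+n(X\cdot X)|\le K^{2n}|X|$.
\item For every subring $R'$, the set $2X\cap R'$ is a $K^{O(1)}$-approximate subring.
\item $X$ meets at most $Ke^{c(\Gamma)}$ cosets of $\Gamma$.
\end{enumerate}
\end{fact}

\begin{proof}
Part (1) is immediate. For (2), the sums and products lie in $K^{O(1)}$ translates of $X$, and each of these meets $R'$ inside a translate of $2X\cap R'$. For (3), some coset contains a subset $X'\subseteq X$ of size at least $e^{-c(\Gamma)}|X|$, and $|X+X'|\le K|X|$.
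\end{proof}

\section{Compression of random homomorphisms}\label{sec:comp}

In this section $A$ and $D$ are finite abelian groups. The \emph{rank} of $x\in\Hom(A,D)$ is $\rk x=\ell(xA)$. A \emph{slice} is a pair of subgroups $V=(A',D')$, with \emph{size} $|V|=\ell(A/A')+\ell(D')$. We write $x_V\colon A'\to D/D'$ for the induced map. A slice $(A'',D'')$ \emph{extends} $V$ if $A''\subseteq A'$ and $D''\supseteq D'$. Note that
\begin{equation}\label{eq:drop}
\rk x-\rk x_{(A',0)}=\ell\bigl(A/(A'+\ker x)\bigr).
\end{equation}

An ensemble $Y$ is \emph{robust} if $\delta(\phi Y)\le\epsilon_0h(\phi Y)$ for every homomorphism $\phi$ defined on its span. The absolute constant $\epsilon_0>0$ is fixed in the proof below. Homomorphic images of robust ensembles are robust.

\begin{theorem}\label{thm:comp}
Let $Y=(y\mid\omega)$ be an ensemble in $\Hom(A,D)$, and let $r=\EE\rk y$.
\begin{enumerate}
\item There is a slice $V$ with $|V|\le Cr$ and $h(Y_V)\le C\delta(Y)$.
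\item If $Y$ is robust, there is a slice $V$ with $|V|\le Cr$ such that $x_V=0$ for all $x$ in the span of $Y$.
\end{enumerate}
\end{theorem}

By translating fibres, one may take for $r$ the expected rank of the difference of $Y$.

\subsection{Compression up to the doubling}
We start with part (1).

\begin{proof}[Proof of Theorem \ref{thm:comp}(1)]
We iterate the following step.

\begin{clm}
For every $m\ge1$ there are a slice $V$ with $|V|\le C12^mr$ and a refinement $Y^*$ of $Y_V$, of cost $j$, such that $Y^*$ has expected rank at most $r/100$ after translating fibres, and
\[
\delta(Y^*)+j/20\le(1+7\cdot0.9^m)\,\delta(Y).
\]
\end{clm}

Put $\eta=12^{-m-1}/100$. Replace $A$ by a subgroup $A'$ minimizing $\EE\rk(y|_{A'})+\eta\ell(A/A')$. This uses a slice of size at most $r/\eta$. By \eqref{eq:drop} and minimality, independent copies $y_1,y_2$ now satisfy
\begin{equation}\label{eq:ker}
\EE\,\ell\bigl(A/(\ker y_1+\ker y_2)\bigr)\le\eta r.
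\end{equation}
This persists when $D$ is replaced by a quotient.

For an independent random homomorphism $N$, let $n(N)=\EE\rk N$ and $j(N)=\Delta(N,Y)$. The refinement $Y^N=Y|(y+N)$ has cost $j(N)$, and expected rank $n(N)$ after translation. Write $2N$ for a sum of two independent copies. Conditioning $y_1+y_2$ only on the sum of the two observations gives
\begin{equation}\label{eq:gain}
\delta(Y)-\delta(Y^N)\ge\Delta(2N,Y+Y)-j(N)=j(2N)+\Delta(Y+2N,Y)-j(N).
\end{equation}

Next we construct a new variable $N^\sharp$ from $N$. Let $g=y_1+y_2+N_1$ and $M=(y_1+N_2\mid\omega_1,\omega_2,g)$. Given the $\omega$'s, the pair $(y_1+N_2,g)$ has entropy at least $2h(Y+N)$, while $(y_0+y_1+N_2,g)$ has entropy at most $2h(Y+Y+N)$. Hence $\Delta(M,Y)\le2\Delta(Y+N,Y)$. Moreover $y_1(\ker y_1+\ker y_2)\subseteq gA+N_1A$. So by \eqref{eq:ker}, the expected rank of $y_1+N_2$ modulo $gA$ is at most $\eta r+2n(N)$. By averaging, there is a fibre $N^\sharp$ of $M$, with $\rk g\le3(2r+n(N))$, such that after replacing $D$ by $D/gA$,
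\[
j(N^\sharp)\le6\Delta(Y+N,Y),\qquad n(N^\sharp)\le3\eta r+6n(N).
\]
Here the right-hand sides are computed before the replacement.

Start with $N=0^\sharp$, so that $j(N)\le6\delta(Y)$. If the left side of \eqref{eq:gain} is at least $j(N)/20$, stop. Otherwise $j(2N)\le0.9j(N)$ or $\Delta(Y+2N,Y)\le0.15j(N)$. Replace $N$ by $2N$ or by $(2N)^\sharp$ accordingly; this multiplies $j(N)$ by at most $0.9$. Stop in any case after $m$ rounds. Throughout, $n(N)\le12^{m+1}\eta r=r/100$, and each round adds $O(r)$ to the slice. Then $Y^*=Y^N$ proves the claim. If all $m$ rounds were run, we use $j\le6\cdot0.9^m\delta(Y)$ and $\delta(Y^*)\le\delta(Y)+j$.

Now apply the claim repeatedly, with $m=1,2,\dots$. The sizes sum to $O(r)$ and the costs sum to $O(\delta(Y))$. The slices stabilize, since the groups are finite. The expected ranks tend to zero, and hence so do the remaining entropies. For the final slice, $h(Y_V)$ is therefore at most the sum of the costs.
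\end{proof}

\subsection{Slices in general position}
The next lemma is an entropy version of the tensor product theorem of Faltings and W\"ustholz \cite{FW}. As in Totaro's proof \cite{To}, we use an optimal filtration in the sense of Kempf \cite{Ke}.

\begin{lemma}\label{lem:generic}
Let $U=(A_U,D_U)$ be a random slice such that, for all subgroups $A'$ and $D'$,
\[
\EE\,\ell\bigl(A/(A'+A_U)\bigr)\le\theta_1\ell(A/A'),\qquad \EE\,\ell(D'\cap D_U)\le\theta_2\ell(D').
\]
Then every ensemble $Z$ in $\Hom(A,D)$ satisfies $\EE_U h(Z_U)\ge(1-\theta_1-\theta_2)h(Z)$.
\end{lemma}

\begin{proof}
A \emph{filtration} of a finite abelian group is a function $v$ to $\mathbb{R}\cup\{\infty\}$, infinite exactly at $0$, whose level sets $v_{\ge s}$ are subgroups. For a subgroup $W$ put
\[
\langle v,W\rangle=\sum_s s\,\ell\bigl((W\cap v_{\ge s})/(W\cap v_{>s})\bigr),\qquad
\|v\|^2=\sum_s s^2\ell(v_{\ge s}/v_{>s}).
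\]
For small $\tau>0$, define a filtration $v^W$ by adding $\tau$ to $v(g)$ whenever $g\in W+v_{>v(g)}$. Then $\|v^W\|^2=\|v\|^2+2\tau\langle v,W\rangle+O(\tau^2)$.

Write $h=h(Z)$. The function $\kappa(\Lambda)=h-h(Z/\Lambda)$ on subgroups of $\Hom(A,D)$ is increasing and supermodular. For a filtration $f$ of $\Hom(A,D)$, let $\deg f=\sum_s s(\kappa(f_{\ge s})-\kappa(f_{>s}))$. This is increasing in $f$, and adding a constant $a$ to $f$ adds $ah$ to it. By supermodularity,
\[
\deg f^\Lambda-\deg f\ge\tau\sum_s\bigl(\kappa(\Lambda\cap f_{\ge s})-\kappa(\Lambda\cap f_{>s})\bigr)=\tau\kappa(\Lambda).
\]

Filtrations $v$ of $A$ and $u$ of $D$ induce $f(z)=\min_{a\ne0}(u(za)-v(a))$. Choose them to maximize $\deg f-\frac12\|u\|^2-\frac12\|v\|^2$. The maximum exists, because this expression is continuous and $\deg f$ grows at most linearly. Truncating at zero shows that $u\ge0\ge v$ on nonzero elements. Adding constants shows that $\langle u,D\rangle=-\langle v,A\rangle=h$.

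Fix $U$ and let $\Lambda=\{z:z_U=0\}$. Let $f'$ be induced by $v^{A_U}$ and $u^{D_U}$. Clearly $f'\ge f-\tau$. For $z\in\Lambda$ we have $f'(z)\ge f(z)$. Indeed, if the value of $v$ at $a$ was raised, write $a=a_1+a_2$ with $v(a_1)>v(a)$ and $a_2\in A_U$. As $za_2\in D_U$, both $za_1$ and $za_2$ have new value at least $f(z)+v(a)+\tau$. It follows that $f'\ge f^\Lambda-\tau$, and so $\deg f'\ge\deg f-\tau h(Z_U)$. Letting $\tau\to0$, maximality gives
\[
h(Z_U)\ge-\langle v,A_U\rangle-\langle u,D_U\rangle
=\int_0^\infty\Bigl[\ell\bigl(A_U/(A_U\cap v_{\ge-s})\bigr)-\ell(D_U\cap u_{\ge s})\Bigr]ds.
\]
By hypothesis, the expected integrand is at least $(1-\theta_1)\ell(A/v_{\ge-s})-\theta_2\ell(u_{\ge s})$. Both lengths integrate to $h$.
\end{proof}

\subsection{Exact compression}
We now remove the error term.

\begin{proof}[Proof of Theorem \ref{thm:comp}(2)]
Let $\eta$ be a small absolute constant. Put $r(V)=\EE\rk y_V$ and $s(V)=|V|+r(V)/\eta$. Let $V_0$ minimize $s$. While $h(Y_{V_i})>0$, choose an extension $V_{i+1}$ of $V_i$, of smaller entropy, minimizing
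\[
\lambda_i=\frac{s(V_{i+1})-s(V_i)}{h(Y_{V_i})-h(Y_{V_{i+1}})}.
\]
By induction, $0\le\lambda_0\le\lambda_1\le\cdots$, and no extension of any $V_i$ has smaller $s$. Let $s_i$ and $h_i$ be the numerator and denominator of $\lambda_i$. Put $r_i=r(V_i)-r(V_{i+1})$ and $\delta_i=\delta(Y_{V_i}|y_{V_{i+1}})$.

\begin{clm}
$s_i\le10r_i/\eta+C\lambda_i\delta_i$.
\end{clm}

Rename the groups so that $V_i$ is trivial. Write $V_{i+1}=V=(A',D')$ and $n=|V|\ge s_i$. We may assume $r_i\le\eta n/10$, so that $s_i\ge0.9n$. By Pontryagin duality, we may also assume $\ell(A/A')\le n/2$.

Let $Z=Y_{(A',0)}|y_V$, so that $\delta(Z)\le\delta_i$. Each fibre $Z_\nu$ determines $A_\nu=\ker y_V$. The expected rank of $y|_{A_\nu}$ is at most $r_i$. Apply part (1) to the restriction of $Z_\nu$ to $A_\nu$. We obtain slices $U_\nu=(A'_\nu,D_\nu)$, with $A'_\nu\subseteq A_\nu$, such that
\[
\EE\bigl[\ell(A_\nu/A'_\nu)+\ell(D_\nu)\bigr]\le C\eta n,\qquad \EE_\nu h(Z_{U_\nu})\le C\delta_i.
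\]
The second bound uses Fact \ref{fact:ent}(4) and the consequence $\EE\delta(Z_\nu)\le2\delta(Z)$ of the triangle inequality. No extension of $V$ has smaller $s$, so \eqref{eq:drop} gives, for all $A''\subseteq A'$,
\[
\EE\,\ell\bigl(A'/(A''+A'_\nu)\bigr)\le\eta\ell(A'/A'')+C\eta n.
\]
Choose $A''\subseteq A'$ and $D''\subseteq D$ to maximize, respectively,
\[
\EE\,\ell\bigl(A'/(A''+A'_\nu)\bigr)-\tfrac14\ell(A'/A'')
\quad\text{and}\quad
\EE\,\ell(D''\cap D_\nu)-\tfrac14\ell(D'').
\]
Both maxima are nonnegative. Hence $W=(A'',D'')$ has size at most $n/2+C\eta n\le0.6n$. By maximality and the modular law, the slices induced by the $U_\nu$ on $A''$ and $D/D''$ satisfy Lemma \ref{lem:generic} with $\theta_1=\theta_2=1/4$. Thus $h(Z_W)\le C\delta_i$, and $h(Y_W)\le h(Y_V)+C\delta_i$. The choice of $V$ now gives
\[
0.6n\ge\lambda_i\bigl(h(Y)-h(Y_W)\bigr)\ge s_i-C\lambda_i\delta_i.
\]
Since $s_i\ge0.9n$, the claim follows.

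Fibring and robustness give $\sum_{i\ge j}\delta_i\le\delta(Y_{V_j})\le\epsilon_0\sum_{i\ge j}h_i$ for every $j$. The $\lambda_i$ increase, so summation by parts gives $\sum\lambda_i\delta_i\le\epsilon_0\sum s_i$. For small $\epsilon_0$, the claim implies $\sum s_i\le20r/\eta$. As $s(V_0)\le r/\eta$, the last slice has size at most $21r/\eta$.
\end{proof}

\begin{corollary}\label{cor:mix}
There is an absolute $c_0\in(0,1]$ with the following property. Let $y$ be the difference of a robust ensemble with span $\Lambda\subseteq\Hom(A,D)$. Suppose that $0<\lambda\le1$ and $\ell(\Lambda A')\ge\lambda\ell(A')$ for all subgroups $A'$. Then every ensemble $Z$ in $A^{\oplus n}$ satisfies $\EE_y h(yZ)\ge c_0\lambda h(Z)$, where $y$ acts coordinatewise.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:comp}(2) to the restrictions to $A'$. We get $A''\subseteq A'$ with $\ell(A'/A'')+\ell(\Lambda A'')\le C\,\EE\ell(yA')$. The left side is at least $\lambda\ell(A')$, so $\EE\ell(A'\cap\ker y)\le(1-c_0\lambda)\ell(A')$. Identify $A^{\oplus n}$ with $\Hom((\ZZ/|A|\ZZ)^n,A)$, and use Lemma \ref{lem:generic} with $\theta_1=0$ and $D_U=\ker y$.
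\end{proof}

\section{Passing to a subring}\label{sec:ring}

This section constructs the ring $S$. Fix an integer $m>3/c_0$, then a sufficiently large multiple $k$ of $m$, and then a sufficiently small $\epsilon>0$. All three are absolute. Constants denoted by $C$ do not depend on $\epsilon$, but those implicit in $O(L)$ may.

\subsection{The minimizing subgroup}
Let $\Gamma$ be an additive subgroup of $R$. A \emph{$\Gamma$-solution} is a random tuple $T=(\ba,\ba',\bb,\bb',z,z')$ with the following properties. Each of $\ba,\ba',\bb,\bb'$ is uniform on $X^{\times k}$, and each of $z,z'$ is uniform on $X$. The elements $\alpha_j=a_j-a'_j$, $\beta_j=b_j-b'_j$ and $z'-z$ lie in $\Gamma$, and
\[
\sum_{j=1}^k\alpha_j\beta_j=z'-z.
\]
Put
\[
\Phi(\Gamma)=(4k+1)\log|X|-2k\,c(\Gamma)-\max_T\HH(T)\ \ge0.
\]
Then $\Phi(R)=O(L)$. To see this, take $\ba,\ba',\bb,z$ independent, and resample $(\bb,z)$ given $\ba,\ba'$ and $\sum\alpha_jb_j+z$. The last variable takes at most $K^{4k}|X|$ values.

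For a solution $T$, define
\begin{align*}
o&=\Bigl(\ba,\ \ba',\ \sum\alpha_jb_j+z,\ \bb\bmod\Gamma,\ z\bmod\Gamma\Bigr),\\
o'&=\Bigl(\bb,\ \bb',\ \sum a_j\beta_j+z,\ \ba\bmod\Gamma,\ z\bmod\Gamma\Bigr).
\end{align*}
By strict concavity of entropy, the optimal solution is unique. So it is invariant under exchanging $(\bb,z)$ with $(\bb',z')$, which fixes $o$. These two pairs are then conditionally independent copies given $o$, since that coupling is a solution with at least as much entropy. The same holds for $(\ba,z)$ and $o'$.

Thus the optimal solution gives two refinements $\bA=(\ba\mid o')$ and $\bB=(\bb\mid o)$ of $k$ independent copies of $X_\Gamma$. Their differences are $(\alpha_j)$ and $(\beta_j)$. For $\Gamma'\subseteq\Gamma$, let $h=h(X_\Gamma/\Gamma')=c(\Gamma')-c(\Gamma)$, and let $i$ be either of
\[
kh-h(\bA/\Gamma'^{\oplus k}),\qquad kh-h(\bB/\Gamma'^{\oplus k}).
\]
Call $\Gamma'$ \emph{closed} if $\Gamma'\Gamma'\cap\Gamma\subseteq\Gamma'$.

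\begin{lemma}\label{lem:move}
$\Phi(\Gamma')\le\Phi(\Gamma)-i+h$. If $\Gamma'$ is closed, then $\Phi(\Gamma')\le\Phi(\Gamma)-i$.
\end{lemma}

\begin{proof}
By symmetry, take $i$ associated with $\bB$. Replace $(\bb',z')$ by a conditionally independent copy of $(\bb,z)$ given $o$ and $\bb\bmod\Gamma'$. This lowers the entropy by $kh-i$.

In the new solution, we may assume $\HH(\ba\mid o')\ge\HH(\ba'\mid o')$. Replace $(\ba',z')$ by a conditionally independent copy of $(\ba,z)$ given $o'$ and $(\ba,z)\bmod\Gamma'$. This gives a $\Gamma'$-solution, and lowers the entropy by at most $(k+1)h$. If $\Gamma'$ is closed, then $o'$ and $\ba\bmod\Gamma'$ determine $z\bmod\Gamma'$, so the loss is at most $kh$.
\end{proof}

Fix a subgroup $\Gamma_0$ with $c(\Gamma_0)=O(L)$. Except in Theorem \ref{thm:tf}, we take $\Gamma_0=R$. From now on, $\Gamma\subseteq\Gamma_0$ minimizes
\[
\Phi(\Gamma)+\frac2\epsilon\,\delta(X_\Gamma)+\epsilon\,c(\Gamma).
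\]
This expression depends only on the partition of $X$ into cosets. So the minimum exists, and we may assume that $\Gamma$ is the span of $Y:=X_\Gamma$. In particular, $\Gamma$ is finitely generated. The value at $\Gamma_0$ is $O(L)$, so
\begin{equation}\label{eq:cost}
c(\Gamma)=O(L).
\end{equation}
Lemma \ref{lem:move} and fibring show that, for every $\Gamma'\subseteq\Gamma$,
\begin{equation}\label{eq:term}
\delta(Y/\Gamma')\le\epsilon h,\qquad i\le2h,\qquad\text{and } i\le\epsilon h\text{ if $\Gamma'$ is closed.}
\end{equation}

Divide $\{1,\dots,k\}$ into blocks of size $m$. Let $\bA_*$ consist of the coordinates of $\bA$ in a uniformly random block, with the choice of block included in the condition. Define $\bB_*$ likewise.

\begin{lemma}\label{lem:robust}
The ensembles $\bA_*$ and $\bB_*$ are robust, with span $\Gamma^{\oplus m}$.
\end{lemma}

\begin{proof}
Let $\phi(x_1,\dots,x_m)=\sum\phi_jx_j$ be a homomorphism, and put $P=\sum\phi_jY$. Then $h(\phi_jY)\le h(P)$, so $\delta(P)\le m\epsilon h(P)$. For $\Gamma'=\bigcap\ker\phi_j$, we get $i\le2mh(P)$ from \eqref{eq:term}. The blocks of $\ba$ are independent, so the amounts of information that $o'$ carries about them modulo $\Gamma'$ sum to at most $i$. Hence $\phi\bA_*$ refines $P$ at cost at most $2m^2h(P)/k$. Fact \ref{fact:ent}(4) gives robustness. Also, $h(\phi\bA_*)=0$ forces $h(P)=0$, and thus $\phi=0$.
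\end{proof}

Let $Y_*$ be the first coordinate of $\bA_*$, and let $\alpha\in2X\cap\Gamma$ be its difference. Define $\beta$ in the same way from $\bB_*$. The ensemble $Y_*$ is robust and spans $\Gamma$. If $\Gamma'$ is closed, then $Y_*/\Gamma'$ refines $Y/\Gamma'$ at cost at most $\epsilon h$. Finally, put
\[
S=\Gamma+\Gamma\Gamma.
\]

\begin{lemma}\label{lem:local}
Let $\pi\colon\Gamma\to A$ and $\psi\colon S\to D$ be additive. Suppose that $\psi(xy)=x\cdot\pi(y)$ for $x,y\in\Gamma$ and some biadditive map $\Gamma\times A\to D$. With $h$ and $i$ associated with $\ker\pi$ and $\bB$,
\[
\EE\,\Delta\Bigl(\psi Y,\ \sum_{j=1}^k\alpha_j\cdot\pi Y\Bigr)\le\delta(\psi Y)+k\epsilon h+i.
\]
Here the $\alpha_j$ are held fixed inside the expectation. The mirror statement holds for the $\beta_j$.
\end{lemma}

\begin{proof}
A value of $o$ fixes the $\alpha_j$. The corresponding fibre $M_o$ of $-\sum\alpha_j\cdot\pi b_j$ is a translate of the fibre of $\psi z$. Since $(z\mid o)$ refines $Y$, we have $\EE\Delta(\psi Y,M_o)\le\delta(\psi Y)$. Fact \ref{fact:ent}(4), applied to $\pi\bB$, gives
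\[
\EE\,\Delta\Bigl(M_o,-\sum\alpha_j\cdot\pi Y\Bigr)\le k\delta(\pi Y)+i.
\]
Now use the triangle inequality, and the fact that $(\alpha_j)$ and $(-\alpha_j)$ have the same law.
\end{proof}

\subsection{Exact invariance}
The following criterion converts \eqref{eq:term} into an algebraic statement.

\begin{lemma}\label{lem:inv}
Let $N\subseteq N'$ be subgroups of a left module over a subring containing $\Gamma$. Suppose that $\Gamma N\subseteq N'$, that $N'/N$ is torsion, and that
\[
\ell\bigl((\Gamma Z+N')/N'\bigr)\ge\ell(Z/N)/m
\]
whenever $N\subseteq Z\subseteq N'$ and $Z/N$ is finite. Then $\Gamma N\subseteq N$. The same holds for right modules.
\end{lemma}

\begin{proof}
The subgroup $\Gamma'=\{y\in\Gamma:yN\subseteq N\}$ is closed. Choose $v_1,\dots,v_n\in N$ such that the kernel of $\pi(y)=(yv_j+N)_j$ partitions $X$ in the same way as $\Gamma'$. The two subgroups then have the same $h$ and $i$. The coordinates of $\pi(\Gamma)$ generate a finite subgroup of $N'/N$.

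Put $\psi(x)=(xv_j+N')_j$. Then $\psi(\Gamma)=0$ and $\psi(xy)=x\cdot\pi(y)$. Corollary \ref{cor:mix}, Lemma \ref{lem:local} and \eqref{eq:term} give
\[
c_0h/m\le\EE\,h(\alpha\cdot\pi Y)\le(k+1)\epsilon h.
\]
Hence $h=0$, that is, $\Gamma'=\Gamma$.
\end{proof}

\begin{proposition}\label{prop:ring}
$S$ is a ring, and its additive rank is at most $(m+1)\rank\Gamma$.
\end{proposition}

\begin{proof}
Write $\widehat G=\Hom(G,\QQ/\ZZ)$. The group $\widehat R$ is a left $R$-module under $(x\chi)(y)=\chi(yx)$. We apply Lemma \ref{lem:inv} to $N=S^\perp$ and $N'=\Gamma^\perp$; its conclusion says that $S\Gamma\subseteq S$. The group $N'/N$ is dual to the finitely generated group $S/\Gamma$, so it is torsion. It remains to show that $\ell(\Gamma Z)\ge\ell(Z)/m$ for each finite subgroup $Z\subseteq N'/N$, where $\Gamma Z$ is taken in $\widehat R/N'=\widehat\Gamma$.

Suppose this fails for $Z$. Passing to a subgroup, assume that $\tau=\ell(\Gamma Z)/\ell(Z)<1/m$ is the least such ratio among nonzero subgroups of $Z$. We have $\tau>0$, because $\Gamma\Gamma$ generates $S/\Gamma$. Let $A=\widehat{\Gamma Z}$ and $D=\widehat Z$. Evaluation gives surjections $\pi\colon\Gamma\to A$ and $\psi\colon S\to D$. They satisfy $\psi(\Gamma)=0$ and $\psi(yx)=\pi(y)\cdot x$ for the dual pairing $A\times\Gamma\to D$.

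For a subgroup $A'\subseteq A$, let $Z'=(A'\Gamma)^\perp\subseteq Z$. Then $\Gamma Z'$ annihilates $A'$, so
\[
\ell(A/A')\ge\ell(\Gamma Z')\ge\tau\ell(Z')=\ell(A)-\tau\ell(A'\Gamma).
\]
Thus $\ell(A'\Gamma)\ge m\ell(A')$. Any subgroup of $A^{\oplus m}$ has a coordinate projection with at least $1/m$ of its length. So the maps $A^{\oplus m}\to D$ given by $\Gamma^{\oplus m}$ satisfy Corollary \ref{cor:mix} with $\lambda=1$. Applying that corollary to $\bB_*$, and then Lemma \ref{lem:local}, gives
\[
c_0m\,h(\pi Y)\le\EE\,h\Bigl(\sum_{j=1}^k\pi Y\cdot\beta_j\Bigr)\le3h(\pi Y).
\]
Hence $h(\pi Y)=0$ and $A=0$, contradicting $\tau>0$.

For the rank, take $Z=\Hom(S/\Gamma,\ZZ/p\ZZ)$ with $p$ a large prime.
\end{proof}

For subgroups $H,N$ of a finite $S$-bimodule, put
\begin{align*}
\dist(N,H)&=\ell\bigl((N+H)/(N\cap H)\bigr),\\
\rho(H)&=\EE\,\ell\bigl((H+\alpha H)/H\bigr)+\EE\,\ell\bigl((H+H\beta)/H\bigr).
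\end{align*}

\begin{proposition}\label{prop:near}
For every subgroup $H$ of a finite $S$-bimodule $E$, there is a sub-bimodule $N$ with $\dist(N,H)\le C\rho(H)$.
\end{proposition}

\begin{proof}
We use a minimization in the style of Petridis \cite{Pe}. Let $N$ be a subgroup of maximal order among those minimizing
\[
f(N)=\ell(N+\Gamma N)-\ell(N)+\tfrac12\dist(N,H).
\]
Theorem \ref{thm:comp}(2), applied to the image of $Y_*$ in $\Hom(H,E/H)$, gives $N_0\subseteq H$ with $f(N_0)\le C\rho(H)$. Hence $\dist(N,H)\le C\rho(H)$. Put $N'=N+\Gamma N$. For $N\subseteq Z\subseteq N'$, the inequality $f(Z)\ge f(N)$ gives $\ell((\Gamma Z+N')/N')\ge\ell(Z/N)/2$. By Lemma \ref{lem:inv}, $N$ is a left submodule.

Suppose that $H$ is a right submodule, and let $x\in S$. For a subgroup $G$, put $G^+=G+Gx$ and $G^-=\{g\in G:gx\in G\}$. Then $\ell(G^+)+\ell(G^-)=2\ell(G)$. Applying this to $N$, $N+\Gamma N$ and $N+H$ gives $f(N^+)+f(N^-)\le2f(N)$. So $N^+$ is a minimizer, and $Nx\subseteq N$ by maximality.

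In general, first replace $H$ by a nearby right submodule, using the mirror image of the first paragraph. This multiplies $\rho(H)$ by at most a constant.
\end{proof}

\section{Growth in semi-simple quotients}\label{sec:growth}

This section shows that an ensemble with much less entropy than $Y$ must grow under addition or multiplication. Define the \emph{defect} of an ensemble $P$ in an $S$-bimodule by
\[
d(P)=\delta(P)+\EE\,\Delta(P,\alpha P)+\EE\,\Delta(P,P\beta).
\]
Each of the three terms satisfies the fibring inequality for sub-bimodules. By \eqref{eq:cost} and Fact \ref{fact:app}(1), $d(Y)=O(L)$.

Let $Q$ be a nonzero finite semi-simple quotient ring of $S$, and let $Y_Q$ be the image of $Y$. If $W'\subseteq W$ are ideals of $Q$, we identify the bimodule $W/W'$ with the corresponding quotient ring of $Q$. The kernel of $\Gamma\to Q$ is closed, so Lemma \ref{lem:local} with $\psi=\pi$ gives
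\begin{equation}\label{eq:localdefect}
d(Y_Q)\le(2k+5)\epsilon\,h(Y_Q).
\end{equation}

We will also need that few elements have low rank:
\begin{equation}\label{eq:count}
\HH(w)\le\tfrac1{10}\ell(Q)+10\,\EE\,\ell(Qw)\quad\text{for every random $w\in Q$},
\end{equation}
and likewise with $wQ$. Indeed, $M_n(\mathbb{F}_q)$ has at most $q^{2nj}$ matrices of rank $j$, each generating a left ideal of order $q^{nj}$. So $\sum_{w\in Q}|Qw|^{-10}\le|Q|^{1/10}$, and \eqref{eq:count} is Gibbs' inequality.

Call an ensemble $P$ in $Q$ \emph{$u$-full} if $h(P/W)\ge u\ell(Q/W)$ for every ideal $W$. Up to the defect, this property passes from ideals to all subgroups.

\begin{lemma}\label{lem:hom}
Let $P$ be $u$-full in $Q$, with $u>0$. Suppose that $Q$ is simple or that $u\ge u_0>0$. Then every additive subgroup $G$ satisfies
\[
h(P/G)\ge\tfrac u4\,\ell(Q/G)-C_{u_0}d(P).
\]
\end{lemma}

\begin{proof}
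We use a Harder--Narasimhan filtration. For $v>0$, let $W_v=W_v(P)$ be the largest subgroup minimizing the submodular function $h(P/W)+v\ell(W)$. The minimum is concave in $v$, with derivative $\ell(W_v)$ almost everywhere. Hence $\int_0^\infty\ell(W_v)\,dv=h(P)$. For every subgroup $G$, minimality gives
\begin{equation}\label{eq:hn}
h(P/G)\ge h\bigl(P/(W_v\cap G)\bigr)-h(P/W_v)\ge v\,\ell\bigl(W_v/(W_v\cap G)\bigr).
\end{equation}

Let $x$ be an additive endomorphism, $Z=P+xP$ and $G=W_v(Z)$. Condition on the first copy of $P$, and on the second copy modulo $W_v$. The second inequality in \eqref{eq:hn}, for $x^{-1}G$, then gives
\[
h(Z/G)-h\bigl(Z/(G+xW_v)\bigr)\ge v\,\ell\bigl((G+xW_v)/G\bigr).
\]
So $xW_v\subseteq G$, and similarly $W_v\subseteq G$. Integrating in $v$ yields $\int\rho(W_v)\,dv\le d(P)$. Let $N_v$ be an ideal nearest to $W_v$, at distance $e_v$. By Proposition \ref{prop:near}, $\int e_v\,dv\le Cd(P)$. Fix $v\in[u/4,u/2]$ with $e_v\le Cd(P)/u$. By \eqref{eq:hn}, it suffices to show that $\ell(Q/N_v)\le C_{u_0}d(P)/u$.

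If $u\ge u_0$, this follows from $h(P/W_v)\le v\ell(Q/W_v)$, which gives
\[
u\ell(Q/N_v)\le h(P/N_v)\le\tfrac u2\ell(Q/N_v)+2e_v.
\]
If $Q$ is simple, we may assume $N_v=0$. As $\ell(W_{v'})$ is non-increasing, $e_{v'}=\ell(W_{v'})$ for all $v'\ge v$. Therefore $u\ell(Q)\le h(P)\le v\ell(Q)+Cd(P)$, which suffices.
\end{proof}

Call $(Q,t)$ \emph{admissible} if either $Q$ is simple and $h(Y_Q)=t\ell(Q)$, or $t=0.4$ and $Y_Q$ is $t$-full. In both cases $t>0$ and $h(Y_Q)\le3t\ell(Q)$. Admissibility passes to nonzero quotients of $Q$.

\begin{proposition}\label{prop:gap}
There is an absolute $s\in(0,1)$ with the following property. For every $\sigma\in(0,s)$ there is $c_\sigma>0$ such that, if $(Q,t)$ is admissible, $P$ is $\sigma t$-full in $Q$, and $h(P)\le st\ell(Q)$, then $d(P)\ge c_\sigma t\ell(Q)$.
\end{proposition}

\begin{proof}
Write $\ell=\ell(Q)$ and $d=d(P)$. We may assume $d\le st\ell$. Since $\epsilon$ is chosen after $s$, \eqref{eq:localdefect} lets us assume $d(Y_Q)+\epsilon h(Y_Q)\le st\ell$.

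Let $a,a'$ be two conditionally independent samples of the image of $Y_*$ in $Q$, with common condition $\omega$. Independently, take copies $(b\mid\omega_1)$ and $(z\mid\omega_2)$ of $P$. Let $(b',z')$ be a conditionally independent copy of $(b,z)$ given
\[
\nu=\bigl(a,\ a',\ \omega,\ \omega_1,\ \omega_2,\ (a-a')b+z\bigr).
\]
Then $P^*=(b\mid\nu)$ refines $P$ at cost $\EE\Delta(P,\alpha P)\le d$, and its difference is $w=b-b'$. It follows that $\HH(b,b'\mid a,a',\omega,\omega_1,\omega_2)\ge2h(P)-d$. Hence, with $u=(a',\omega,\omega_1,\omega_2,b,b')$, the ensemble $(a\mid u)$ refines $Y_Q$ at cost at most $\epsilon h(Y_Q)+d$.

Since $(a-a')w=z'-z$, we have $\HH(aw\mid u)\le2h(P)$. Fact \ref{fact:ent}(4) gives $\EE_w h(Y_Qw)\le Cst\ell$. Applying Lemma \ref{lem:hom} to $Y_Q$ and the left annihilator of $w$, we obtain
\[
\EE\,\ell(Qw)\le Cs\ell.
\]

Regard elements of $Q$ as right multiplication maps, and apply Theorem \ref{thm:comp}(1) to $P^*$. The elements vanishing on the resulting slice form a subgroup $G$. We have $h(P/G)\le Cd$, and $\ell(Qg)\le Cs\ell$ for all $g\in G$. If $s$ is small, \eqref{eq:count} gives $\ell(G)\le\ell/2$. Now Lemma \ref{lem:hom} for $P$, with $u_0=0.4\sigma$, gives $\sigma t\ell/8\le C_\sigma d$.
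\end{proof}

\section{Structure of finite approximate subrings}\label{sec:structure}

In this section we run the random walk, and deduce Theorems \ref{thm:main} and \ref{thm:fbn}.

\subsection{The random walk}
Let $(Q,t)$ be admissible, and let $\pi\colon E\to Q$ be a homomorphism of $S$-bimodules. For an ensemble $B$ in $E$ and an ideal $W'$ of $Q$, write $B_{W'}=B|\pi^{-1}(W')$. A \emph{state} is a pair $(B,W)$, where $W$ is an ideal containing the span of $\pi B$, and
\[
h(\pi B/W')\ge st\,\ell(W/W')\quad\text{for all ideals }W'\subseteq W.
\]
Fix a sufficiently small absolute $\theta\le1/800$. Put $\sigma=\theta s/2$ and $c_1=\min(\sigma,c_{\sigma/2})$. The \emph{energy} of a state is
\[
F(B,W)=d(B)+c_1t\,\ell(Q/W).
\]

\begin{lemma}\label{lem:repair}
Let $\pi B'$ have span in the ideal $W$, and let $g\ge0$. Suppose that
\[
\max\bigl(g,\ h(\pi B'/W')\bigr)\ge\sigma t\,\ell(W/W')\quad\text{for all ideals }W'\subseteq W.
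\]
Then for some $W_1\subseteq W$, the pair $(B'_{W_1},W_1)$ is a state of energy at most $d(B')+g+c_1t\ell(Q/W)$.
\end{lemma}

\begin{proof}
Choose $W_2\subseteq W$ maximizing $\frac\sigma2t\ell(W/W_2)-h(\pi B'/W_2)$. The maximum is nonnegative, so the hypothesis gives $g\ge\sigma t\ell(W/W_2)$. Next choose $W_1\subseteq W_2$ maximizing $st\ell(W_2/W_1)-h(\pi B'_{W_2}/W_1)$. By the chain rule, $(B'_{W_1},W_1)$ is a state.

The ensemble $\pi B'_{W_2}/W_1$ is $\frac\sigma2t$-full in $W_2/W_1$, and has entropy at most $st\ell(W_2/W_1)$. By Proposition \ref{prop:gap}, its defect is at least $c_1t\ell(W_2/W_1)$. Fibring finishes the proof.
\end{proof}

Call a state \emph{stable} if $d(B)-d(B_{W'})\le\theta h(\pi B/W')$ for all ideals $W'\subseteq W$.

\begin{lemma}\label{lem:steps}
Let $(B,W)$ be a state of energy $F$.
\begin{enumerate}
\item There is a stable state of energy at most $F$ whose ensemble refines $B$.
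\item If $(B,W)$ is stable, there is a state $(B_1,W_1)$, with $B_1$ refining $B^-$, such that $F(B^+,W)+F(B_1,W_1)\le2F$.
\item Suppose that $(B,W)$ is stable, $t=0.4$, and $B$ has span in a sub-bimodule $E_0$. Then there is a state of energy at most $F$ whose ensemble refines $B$ and has span in $SE_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that stability fails at $W'$. Put $B'=B_{W'}$ and $g=d(B)-d(B')$. This refinement costs less than $g/\theta$, so $h(\pi B'/W'')\ge st\ell(W/W'')-g/\theta$ for all $W''\subseteq W$. Lemma \ref{lem:repair} gives a state of energy at most $F$. Its ideal lies in $W'$, which is a proper subset of $W$. Repeat until the state is stable.

(2) Clearly $(B^+,W)$ is a state. Fix $W'$, and put $h=h(\pi B/W')$. For independent copies $b_1,b_2$, let $u_j=\pi b_j+W'$. Conditionally on $\omega_1,\omega_2$, independence gives
\[
\theta h\ge\delta(B)-\delta(B_{W'})=\II(b_1+b_2:u_1,u_2)-h\ge h-2h(\pi B^-/W').
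\]
Hence $h(\pi B^-/W')\ge h/4$. Apply Lemma \ref{lem:repair} to $B^-$ with $g=0$, and use Fact \ref{fact:ent}(3).

(3) Put $B'=B|SE_0$ and $g=d(B)-d(B')$. As $\alpha B$ has span in $SE_0$, we have $\Delta(B,\alpha B)=\Delta(B',\alpha B)$. Therefore
\[
g\ge\EE\bigl[h(B'+\alpha B)-h(B'+\alpha B')\bigr].
\]
The bracket is the information that the sum carries about the coset of the second sample modulo $SE_0$. It does not increase when a homomorphism is applied to the sum. So if $P,P'$ are the images of $B,B'$ in $Q'=W/W'$, then $g\ge\EE h(\alpha P)-2h(P')$.

Stability gives $d(P)\le\theta\ell(Q')$. The image of $\alpha$ in $Q'$ has entropy at least $(1-\epsilon)h(Y_{Q'})\ge0.3\ell(Q')$. By \eqref{eq:count}, $\EE\ell(\alpha Q')\ge\ell(Q')/50$. For small $\theta$, Lemma \ref{lem:hom} now gives $\EE h(\alpha P)\ge st\ell(Q')/400$. Thus $g+2h(P')\ge4\sigma t\ell(Q')$, and Lemma \ref{lem:repair} applies.
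\end{proof}

\begin{proposition}\label{prop:walk}
Suppose that $E$ is finite, and let $(B,W)$ be a state of energy $F$. There is a random sub-bimodule $N\subseteq E$ such that
\[
\EE\,\ell(N)\le h(B)+CF,\qquad \EE\,\ell(Q/\pi N)\le CF/t.
\]
\end{proposition}

\begin{proof}
Fix $\zeta>0$, and repeat the following. Pass to a stable state, and stop if its ensemble has $\delta<\zeta$. Otherwise move to one of the two states in Lemma \ref{lem:steps}(2), each with probability $1/2$. Energy and entropy are nonnegative supermartingales. Each minus step lowers the entropy by at least $\zeta$, so there cannot be more than $\ell(E)/\zeta$ of them in a row. Hence the process stops almost surely, at a state $(B',W')$ with $\EE F(B',W')\le F$ and $\EE h(B')\le h(B)$.

Some fibre $M$ of $B'$ satisfies $\Delta(M,B')+\Delta(B',M)<2\zeta$, and then $\delta(M)<2\zeta$. The laws on $E$ form a compact space. So by Fact \ref{fact:ent}(5), $M$ is within $o(1)$ of the uniform law on a coset of a subgroup $H$, uniformly as $\zeta\to0$. Continuity and the triangle inequality give
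\[
\ell(H)=h(B')+o(1),\qquad h(B'/H)=o(1),\qquad \rho(H)\le d(B')+o(1).
\]
By Proposition \ref{prop:near}, there is a sub-bimodule $N$ with $\dist(N,H)\le Cd(B')+o(1)$. Since $(B',W')$ is a state,
\[
st\,\ell\bigl(W'/(W'\cap\pi N)\bigr)\le h(\pi B'/\pi N)\le Cd(B')+o(1).
\]
Taking expectations proves both bounds up to $o(1)$. Now take a limit of the laws of $N$ as $\zeta\to0$.
\end{proof}

\subsection{Proofs of the structure theorems}
We first apply the walk inside $Q$ itself.

\begin{proposition}\label{prop:sat}
Every finite semi-simple quotient $Q$ of $S$ satisfies
\[
h(Y_Q)\ge0.8\,\ell(Q)\qquad\text{and}\qquad h(Y_Q)\ge\ell(Q)-O(L).
\]
\end{proposition}

\begin{proof}
If $(Q,t)$ is admissible, then $(Y_Q,Q)$ is a state with $E=Q$. Adding the two bounds in Proposition \ref{prop:walk} gives
\begin{equation}\label{eq:sat}
\ell(Q)\le h(Y_Q)+Cd(Y_Q)/t.
\end{equation}
By \eqref{eq:localdefect}, the last term is at most $C\epsilon\ell(Q)\le0.2\ell(Q)$. This proves the first bound for simple $Q$.

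Otherwise write $Q=Q_1\times Q_2$, with $\ell(Q_1)\ge\ell(Q_2)>0$. By induction, the first bound holds for all proper quotients. In particular, $h(Y_Q)\ge0.8\ell(Q_1)\ge0.4\ell(Q)$. So $(Q,0.4)$ is admissible, and the first bound holds for $Q$.

Thus $(Q,0.4)$ is admissible for every nonzero $Q$. The second bound follows from \eqref{eq:sat} and $d(Y_Q)\le d(Y)=O(L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:ring}, $S$ is a ring with finitely generated additive group. By \eqref{eq:cost} and Fact \ref{fact:app}(3), $K^{O(1)}$ cosets of $S$ cover $X$.

Since $h(Y_Q)\le\log|X|$, Proposition \ref{prop:sat} bounds the orders of the finite semi-simple quotients of $S$. So there is a largest one, $Q=S/J$, through which all others factor. The ensemble $Y$ may be taken to have values in $2X\cap S$, so Proposition \ref{prop:sat} also gives (3).

It remains to show that $J$ is nilpotent. Let $T$ be the finite ideal of torsion elements of $S$, and let $n=\rank S$. For every large prime $p$, the $n$-dimensional $\mathbb{F}_p$-algebra $S/(T+pS)$ has no nonzero semi-simple quotient. So its $(n+1)$-st power vanishes. It follows that
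\begin{equation}\label{eq:tors}
S^{n+1}\subseteq T.
\end{equation}
Choose an integer $e\ge1$ with $eS\cap T=0$. The image of $J$ in the finite ring $S/eS$ lies in the radical. Hence a power of $J$ lies in $eS\cap T=0$.
\end{proof}

By \eqref{eq:tors}, the powers of $S$ stabilize at a finite ideal $S^\infty$.

\begin{proposition}\label{prop:one}
Let $0<\gamma\le1/2$. There are a subring $R'\subseteq S$ and a finite ideal $I\lhd R'$ such that $R'/I$ is nilpotent, $K^{O(1/\gamma)}$ cosets of $R'$ cover $X$, and
\[
(1-\gamma)\ell(I)\le\log|2X\cap S^\infty|+O(L).
\]
\end{proposition}

\begin{proof}
Let $\pi\colon S\to Q=S/J$ be the quotient map. If $Q=0$, take $R'=S$ and $I=0$. Otherwise $(Y,Q)$ is a state of energy $O(L)$, with $E=S$ and $t=0.4$. Alternating parts (1) and (3) of Lemma \ref{lem:steps}, we reach a state $(B,W)$ of energy $O(L)$ in which $B$ refines $Y$ and has span in $S^\infty$. Thus $h(B)\le\log|2X\cap S^\infty|$.

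Apply Proposition \ref{prop:walk} with $E=S^\infty$. By Markov's inequality, some value $I$ of the random ideal satisfies $(1-\gamma)\ell(I)\le h(B)+O(L)$ and $\ell(Q/\pi I)=O(L/\gamma)$. Take $R'=I+J$, which has index $|Q/\pi I|$ in $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fbn}]
Replacing $\gamma$ by $\gamma/4$, it suffices to obtain the exponent $1+4\gamma$ for $\gamma\le1/4$. Proposition \ref{prop:one} gives a pair $(R_1,I_1)$. Given $(R_j,I_j)$, apply it again to the $K^{O(1)}$-approximate subring $2X\cap R_j$ of the ring $R_j$, obtaining $(R_{j+1},I_{j+1})$. Then $X$ is covered by $K^{O(j/\gamma)}$ cosets of $R_j$, and $\ell(I_j)\le2\log|X|+O(L)$.

The ideal $S^\infty$ arising inside $R_j$ lies in $I_j$, because $R_j/I_j$ is nilpotent. Put $e_j=\log(|X+I_j|/|X|)$. Counting cosets gives $|4X\cap I_j|\,|X+I_j|\le|5X|\,|I_j|$. Therefore
\[
\ell(I_{j+1})\le\ell(I_j)-e_j+2\gamma\log|X|+O(L).
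\]
Summing over $1\le j\le\lceil1/\gamma\rceil$, we find a $j$ in this range with $e_j\le4\gamma\log|X|+O(L)$. The pair $(R_j,I_j)$ is as required.
\end{proof}

\section{Applications of the structure theorems}

\subsection{Sum-product phenomenon}
We use the following fact from \cite[Remark 2.2]{KM}: if $|A+A|$ and $|A+A\cdot A|$ are at most $K|A|$, then $A-A$ is a $(K^5+K^{19})$-approximate subring.

\begin{proof}[Proof of Theorem \ref{thm:sp}]
We may assume $\varepsilon\le1$. Suppose that the first alternative fails. Then $X=A-A$ is a $2|A|^{19\delta}$-approximate subring, and $|X|\le|A|^{1+2\delta}$ by the Pl\"unnecke--Ruzsa inequality. Apply Theorem \ref{thm:fbn} with $\gamma=\varepsilon/4$. Since $A$ lies in a translate of $X$, this gives the second alternative, provided that $\delta$ is small in terms of $\varepsilon$ and $|A|\ge n_0(\varepsilon)$.

Decrease $\delta$ so that $n^{1+\delta}<n+1$ for all $n<n_0(\varepsilon)$. For the remaining sets, $|A+A|=|A+A\cdot A|=|A|$. Then $A$ is a coset of a finite subgroup $H$, and $A\cdot A$ lies in one coset of $H$. So $H$ is a subring, and we take $R'=I=H$.
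\end{proof}

\subsection{Torsion-free rings}
Here we use the weak polynomial Freiman--Ruzsa theorem over the integers \cite[Theorem 1.3]{GGMT}: a finite set $X\subseteq\ZZ^n$ with $|X+X|\le K|X|$ has a subset $X'$ of size at least $K^{-O(1)}|X|$ and affine dimension $O(\log K)$.

\begin{proof}[Proof of Theorem \ref{thm:tf}]
The group generated by $X$ is free abelian, so $X$ has such a subset $X'$. Let $\Gamma_0$ be generated by $X'-X'$. It has rank $O(L)$. Since $|X+X'|\le K|X|$, the set $X$ meets $K^{O(1)}$ of its cosets. Run Section \ref{sec:ring} with this $\Gamma_0$. Proposition \ref{prop:ring} gives $n=\rank S=O(L)$, and \eqref{eq:tors} gives $S^{n+1}=0$.
\end{proof}

In the notation of \cite[Problem 1.5]{KM}, we may take $Y=2X\cap S$ and $I=0$. So in torsion-free rings $N_1$ and $N_2$ are polynomial, $N_3=0$, and $N_4$ is logarithmic, simultaneously.

\end{document}
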